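\documentclass[12pt,oneside]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gen}{\mathfrak{g}}
\newcommand{\bL}{\overline{L}}

\begin{document}
\title{On exceptional rational functions whose degree is a power of the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $N$ such that every indecomposable exceptional rational function of degree $p^r>N$ over a finite field of characteristic $p$ either is equivalent to a polynomial, or has degree $p$ and is induced by an isogeny of elliptic curves. No assumption is made on the characteristic, the ramification, or the monodromy group.
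\end{abstract}

\section{Introduction}

Let $q$ be a power of a prime $p$. A function $f\in\F_q(x)$ is a \emph{permutation rational function} if it is bijective on $\PP^1(\F_q)$. It is \emph{exceptional} if it is bijective on $\PP^1(\F_{q^m})$ for infinitely many $m$. Two functions are \emph{equivalent} if they differ by composition, on both sides, with functions of degree one over $\F_q$. Every exceptional function of degree at least two is a composition of \emph{indecomposable} exceptional functions, that is, ones which are not compositions of functions of smaller degree over $\F_q$.

These functions govern a much studied class of permutation polynomials. Let $B(x)=\sum_{i=0}^n b_ix^i\in\F_{q^2}[x]$ and $e\equiv n\pmod{q+1}$. If $x^eB(x^{q-1})$ permutes $\F_{q^2}$, then the \emph{fractional polynomial}
$$g_B(x)=\frac{b_0^qx^n+b_1^qx^{n-1}+\cdots+b_n^q}{b_nx^n+\cdots+b_1x+b_0}$$
permutes the set $\mu_{q+1}$ of $(q+1)$-th roots of unity. Conjugating $g_B$ by a map of degree one from $\mu_{q+1}$ onto $\PP^1(\F_q)$ gives a permutation rational function over $\F_q$; see \cite{Zieve,DZquad}. Bartoli \cite{Bartoli} proved a conjecture of Tu, Zeng, Li, and Helleseth \cite{TZLH} on permutation trinomials by applying the Hasse--Weil bound to a function of this kind of degree three. In arbitrary degree the same bound gives the following.

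\begin{theorem}[{\cite{GTZ}; see \cite{DZlow}}]\label{ThGTZ}
If $q\geq 4n^4$, every permutation rational function of degree $n$ over $\F_q$ is exceptional.
\end{theorem}

The general question behind \cite{Bartoli} is therefore to determine the indecomposable exceptional rational functions. Degrees three and four are treated in \cite{FM,Hou,DZlow}, and degree five in \cite{TF}. Ding and Zieve \cite{DZlow} also settled the indecomposable functions of degrees $8$, $32$, and $128$, and noted that their method reaches no further prime powers. Fan \cite{Fan0,Fan1} described the functions whose Galois closure has genus at most one. The analogous problem over number fields was solved by Guralnick, M\"uller, and Saxl \cite{GMS}, using branch cycles, which are not available for wildly ramified covers. Much more is known for polynomials, where one has a totally ramified point; see \cite{FGS,GM,GZ} and the recent preprint \cite{FanP}.

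In this work we consider arbitrary rational functions whose degree is a power of $p$. We show that in large degree a totally ramified point always exists, apart from one classical family.

\begin{theorem}\label{Main}
There is an absolute constant $N$ with the following property. If $f\in\F_q(x)$ is indecomposable and exceptional of degree $p^r>N$, then one of the following holds.
\begin{enumerate}
\item $f$ is equivalent to a polynomial.
\item $r=1$ and, over $\overline{\F}_q$, $f$ is the map $\mathcal E/G\to\mathcal E'/G$ induced by a separable $G$-equivariant isogeny $\mathcal E\to\mathcal E'$ of degree $p$ between elliptic curves. Here $G$ is a cyclic group of automorphisms of order $2$, $3$, $4$, or $6$.
\end{enumerate}
\end{theorem}

The theorem covers every $r$ when $p>N$, and every $p$ when $r>\log_2N$. The forms over $\F_q$ of the functions in Case 2 are described in \cite{Fan1}. For separable $f$ in Case 1 we also show that the quotient of the Galois closure by the translation subgroup of the monodromy group is rational. This is the situation studied by Guralnick and M\"uller \cite{GM}. For permutation polynomials we obtain a condition on the coefficients.

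\begin{corollary}\label{Cor}
Let $n=p^r>N$ with $r\geq2$, let $q\geq4n^4$, and suppose that $g_B$ is indecomposable of degree $n$. If $x^eB(x^{q-1})$ permutes $\F_{q^2}$, where $e\equiv n\pmod{q+1}$, then there is $\gamma\in\mu_{q+1}$ such that $b_{n-i}^q=\gamma b_i$ for all $0<i<n$.
\end{corollary}

One obstacle in the proof is that the Hurwitz bound $|G|\leq84(\gen-1)$ fails in characteristic $p$. We replace it by the following result.

\begin{theorem}\label{Hurwitz}
Let $G$ be a group of automorphisms of a curve of genus $\gen\geq2$ over an algebraically closed field of characteristic $p>0$. If $G$ acts faithfully on a finite set with all orbits of size at most $d$, then $|G|\leq d^{36}(2\gen-2)$.
\end{theorem}

The proof of Theorem \ref{Main} uses the classification of finite simple groups. We do not compute $N$, and we do not classify the functions of degree at most $N$. Some restriction on the degree is necessary, by Remark \ref{Rem121}. The results of Section \ref{Sec:Curve} hold in every degree $p^r$.

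Section \ref{Sec:Curve} studies the Galois closure of $f$ and contains the proof of Theorem \ref{Hurwitz}. Theorem \ref{Main} and Corollary \ref{Cor} are proved in Section \ref{Sec:Proof}. A result on linear groups is deferred to the Appendix.

\section{Investigation of the Galois closure}\label{Sec:Curve}

Curves are smooth, projective, and irreducible over $\K=\overline{\F}_q$, and $\gen$ denotes the genus. We refer to \cite{Sti} for standard facts. If a finite group $H$ acts faithfully on a curve $\cD$, then
\begin{equation}\label{RH}
2\gen(\cD)-2=|H|\,(2\gen(\cD/H)-2)+\sum_{1\neq h\in H}i(h),
\end{equation}
where $i(h)$ is the number of fixed points of $h$, counted with multiplicity. We put
$$\delta(H)=\frac{2\gen(\cD)-2}{|H|}=2\gen(\cD/H)-2+\sum_b\lambda_b .$$
Here $b$ runs over the branch points, and $\lambda_b$ is the different exponent divided by the ramification index $e_b$. Thus $\lambda_b=1-1/e_b$ at a tame point and $\lambda_b\geq1$ at a wild one. The Hurwitz bound says that $\delta(H)\geq1/42$ if $\gen(\cD)\geq2$ and $p\nmid|H|$. The stabilizer of a point has the form $P\rtimes C$, with $P$ a $p$-group and $C$ a cyclic $p'$-group.

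Let $f\in\F_q(x)$ be separable, indecomposable, and exceptional of degree $n=p^r$. Its arithmetic monodromy group is primitive, and its geometric monodromy group is a transitive normal subgroup with cyclic quotient. Exceptionality means that the diagonal is the only common orbit of these two groups on ordered pairs; see \cite[Section 2]{DZlow}.

Suppose that the socle of the arithmetic group is nonabelian, so that it lies in the geometric group. By the O'Nan--Scott Theorem it is a power of a simple group of prime power degree, in product action. By \cite{Gur83} this simple group is $2$-transitive or has subdegrees $1,10,16$. So the socle has a unique largest orbit on pairs, and this is a common orbit, a contradiction.

The two monodromy groups are therefore $V\rtimes A$ and $V\rtimes G$, where $V=\F_p^r$, the group $A\leq GL(V)$ is irreducible, $G\trianglelefteq A$, and $A/G$ is cyclic. Exceptionality now reads as follows:
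\begin{equation}\label{Exc}
\text{if $A=\langle G,\sigma\rangle$, then no element of $\sigma G$ has eigenvalue $1$.}
\end{equation}
Equivalently, no nonzero $G$-orbit on $V$, or on the dual space $W=V^*$, is $A$-invariant.

Let $\cC$ be the Galois closure of $f$ over $\K$. Then $\cC/G$ is rational, and $G$ acts faithfully on $\cY=\cC/V$. For $0\neq\chi\in W$ with stabilizer $G_\chi$, let $\tilde\chi:V\rtimes G_\chi\to\F_p$ be the extension of $\chi$ which is trivial on $G_\chi$. Put
$$\cY_\chi=\cY/G_\chi,\qquad \cZ_\chi=\cC/\ker\tilde\chi .$$
The cover $\cZ_\chi\to\cY_\chi$ is cyclic of degree $p$.

\begin{proposition}\label{Summary}
The following hold.
\begin{enumerate}
\item For every $\chi\neq0$, either $\cY_\chi$ is rational and $\cZ_\chi\to\cY_\chi$ has exactly one branch point, or $\cY_\chi$ is elliptic and this cover is unramified.
\item If $\cC\to\cY$ is ramified, then it is totally ramified at some point, and $f$ is equivalent to a polynomial.
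\item If $\gen(\cY)\geq2$, every nonzero $G$-orbit on $V$ has size at least $(n/r)^{1/38}$.
\end{enumerate}
\end{proposition}

For the first assertion we compare genera through permutation characters, a standard device; see \cite{Gur03}. Let $\zeta$ be a primitive $p$-th root of unity in $\overline{\mathbb Q}_\ell$, where $\ell\neq p$. The permutation representation of $V\rtimes G$ on $V$ is the sum of the trivial representation and of the representations induced from the characters $\zeta^{\tilde\chi}$, one for each nonzero $G$-orbit on $W$. By Frobenius reciprocity, $H^1(\cC,\overline{\mathbb Q}_\ell)^G=0$ if and only if no $\zeta^{\tilde\chi}$ occurs in $H^1(\cC,\overline{\mathbb Q}_\ell)$. Hence
\begin{equation}\label{Crit}
\gen(\cC/G)=0\iff\gen(\cZ_\chi)=\gen(\cY_\chi)\ \text{ for all }\chi\neq0 .
\end{equation}
By \eqref{RH}, the different of $\cZ_\chi\to\cY_\chi$ then has degree $(p-1)(2-2\gen(\cY_\chi))$. Each branch point contributes at least $2(p-1)$, and the first assertion follows. The other two are proved in the next subsections.

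\subsection{Case $\cC\to\cY$ ramified}

For $y\in\cY$ let $V_y\leq V$ be the inertia group of $\cC\to\cY$. We say that $\chi$ is \emph{ramified at $y$} if $\chi(V_y)\neq0$. In this case $y$ lies over the unique branch point of $\cZ_\chi\to\cY_\chi$. So $G_\chi$ is transitive on the points at which $\chi$ is ramified.

Since $W$ is not the union of two proper subspaces, the branch points of $\cC\to\cY$ form one $G$-orbit. Fix one of them, $y$, and let $I=G_y$. Some lift of the Frobenius automorphism to $\K(\cC)$ fixes $y$. Its linear part $\sigma$ generates $A/G$ and normalizes both $I$ and $V_y$.

Suppose that $V_y\neq V$. As $A$ is irreducible, $gV_y\neq V_y$ for some $g\in G$. Let $\Lambda\leq V_y^*$ be the annihilator of $V_y\cap gV_y$, so that $\Lambda\neq0$. We claim that the nonzero elements of any coset $a+\Lambda$ lie in one $I$-orbit.

Choose a nonzero linear form $b$ on $gV_y$ which agrees with $a$ on $V_y\cap gV_y$. For $0\neq a'\in a+\Lambda$ there is $\chi\in W$ extending both $a'$ and $b$. It is ramified at $y$ and at $gy$, so $g=hu$ with $h\in G_\chi$ and $u\in I$. Restricting the equality $\chi\circ g=\chi\circ u$ to $V_y$ gives $b\circ g=a'\circ u$. This proves the claim.

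Hence exactly one $I$-orbit on $V_y^*\setminus\{0\}$ has size prime to $p$, namely the one containing $\Lambda\setminus\{0\}$. This orbit is $\sigma$-invariant. So an element of $\sigma I$ has eigenvalue $1$, contrary to \eqref{Exc}.

Therefore $V_y=V$, and the image of $y$ in $\PP^1$ has a single preimage under $f$. Both of these points are $\F_q$-rational. Moving them to $\infty$ turns $f$ into a polynomial.

\subsection{Case $\gen(\cY)\geq2$}

\begin{proof}[Proof of Theorem \ref{Hurwitz}]
Let $\cD$ be the curve and $\Delta$ the set. We may assume $d\geq2$. Suppose that $\delta(G)<d^{-36}$. Every subgroup $H$ of index at most $d^{12}$ then has $0<\delta(H)<1/42$. So $p$ divides $|H|$, the curve $\cD/H$ is rational, and $\cD\to\cD/H$ has at most three branch points.

The denominator of $\delta(G)$ divides the product of the ramification indices. Hence $|G_y|>d^{12}$ for some $y\in\cD$. For $H$ as above, every point of the orbit $Gy$ has a nontrivial stabilizer in $H$, so $H$ has at most three orbits on $Gy$. Let $m_j$ be the largest number of orbits on $Gy$ of a subgroup of index at most $d^{4j}$. Since $1=m_0\leq m_1\leq m_2\leq m_3\leq3$, we have $m_j=m_{j+1}$ for some $j\leq2$. Let $K$ be a subgroup attaining $m_j$, and let $I=K_y=P\rtimes C$. Every subgroup of index at most $d^4$ in $K$ is transitive on $Ky$. It follows that $I$ and $K$ have the same orbits on $\Delta^4$.

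In particular $K$ permutes the $P$-orbits on $\Delta^2$. On any two of them, each element of $K$ agrees with an element of $C$. By the Chinese Remainder Theorem it agrees with a single element of $C$ on all of them. The kernel $S$ of this action is a $p$-group, because the $2$-closure of a $p$-group is a $p$-group \cite{Wie}. Thus $K=S\rtimes C$, with $S\neq1$ and $|G:K|\leq d^8$.

Take a point of $\Delta$ moved by $S$. Up to conjugacy its stabilizer in $K$ is $S_1C_1$, with $S_1<S$ and $C_1\leq C$. Let $C_2$ be the kernel of $C_1$ on the nonzero $\F_p$-space $S/S_1\Phi(S)$, where $\Phi$ denotes the Frattini subgroup. Then $|C:C_2|\leq|C:C_1|\,|S:S_1|\leq d$. If a prime $\ell$ divides $|C_2|$, then $SC_2$ has a cyclic quotient of order $p\ell$. The kernel has index at most $d^{11}$ in $G$, so this quotient acts faithfully on a rational curve. But $PGL_2$ has no element of order $p\ell$ in characteristic $p$. Hence $C_2=1$ and $|G:S|\leq d^9$.

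For the $p$-group $S$, each $\lambda_b$ is either $1$ or at least $4/3$. So $\cD\to\cD/S$ has exactly one branch point. It is totally ramified, since $\PP^1$ has no unramified cover of degree $p$. Thus $i(h)\geq2$ for $1\neq h\in S$, and \eqref{RH} gives
$$2\gen(\cD)=2|H|\,\gen(\cD/H)+\sum_{1\neq h\in H}(i(h)-2)\qquad\text{for all }H\leq S .$$
Taking $H=S$ we find $h$ with $i(h)>2$. Now let $H$ be the stabilizer in $S$ of a point of $\Delta$ moved by $h$. Comparing the formulas for $H$ and $S$ gives $\gen(\cD/H)>0$. Since $|G:H|\leq d^{10}$, this is a contradiction.
\end{proof}

We return to Proposition \ref{Summary}. Let $O=Gv$ be a nonzero orbit on $V$, of size $d$. The function field of $\cC/G_v$ is generated by two rational subfields of index $d$, namely those fixed by the stabilizers of $0$ and $v$ in $V\rtimes G$. By Riemann's inequality, $\gen(\cC/G_v)\leq(d-1)^2$. Applying \eqref{RH} to $G$ and $G_v$ acting on $\cC$, we get
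$$\frac1{|G|}\sum_{1\neq h\in G}i(h)\,\#\{w\in O:hw\neq w\}=2\gen(\cC/G_v)-2+2d\leq2d^2 .$$
Some $r$ or fewer $A$-conjugates of $O$ span $V$, and $G$ is faithful on their union. Sum the inequality over these orbits, and apply Theorem \ref{Hurwitz} to $\cY$. This gives
$$rd^2\geq\frac1{|G|}\sum_{1\neq h\in G}i(h)\geq\frac{2\gen(\cC)-2}{|G|}\geq n\,\frac{2\gen(\cY)-2}{|G|}\geq nd^{-36},$$
which completes the proof of Proposition \ref{Summary}.

\section{The proof of the main theorem}\label{Sec:Proof}

The main step is to show that $\gen(\cY)\leq1$ for large $n$. Suppose, on the contrary, that there is a sequence of functions as in Section \ref{Sec:Curve} with $\gen(\cY)\geq2$ and $n\to\infty$. Both $p$ and $q$ may vary. We pass to subsequences freely. The words ``bounded'' and ``almost all'' and the symbol $o(1)$ refer to this sequence.

By Proposition \ref{Summary}, all nonzero orbits on $V$ have size at least $n^{1/40}$. So the next result, which is proved in the Appendix, applies.

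\begin{proposition}\label{Structure}
Consider a sequence of irreducible groups $A\leq GL(V)$, with $V=\F_p^r$ and $n=|V|\to\infty$, whose nonzero orbits have size at least $n^{1/40}$. Along a subsequence, $A$ has a normal subgroup $E$, a possibly empty central product of quasisimple groups of Lie type in characteristic $p$, for which one of the following cases occurs.
\begin{enumerate}
\item $V=\bigoplus_L[V,L]$, where $L$ runs over the components of $E$. Each $L$ is classical of rank tending to infinity, and $[V,L]$ is a direct sum of boundedly many copies of its natural module and of the dual.
\item $V=V_1\oplus\cdots\oplus V_k$, where $k$ is bounded and the $V_i$ are $\F_Q$-spaces of bounded dimension. The group $A$ normalizes the algebra $F=\F_Q^k$ and is transitive on the $V_i$. Each $V_i$ is a multiple of an absolutely irreducible $\F_QE$-module. The components of $E$ have order at least $Q^c$ for a fixed $c>0$, and $|A:E(A\cap F^*)|=Q^{o(1)}$.
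\end{enumerate}
\end{proposition}

Since $E$ is perfect and $A/G$ is cyclic, $E\leq G$.

\begin{proposition}\label{NoCase1}
Case 1 in Proposition \ref{Structure} does not occur.
\end{proposition}
\begin{proof}
Write $[V,L]=V_0^a\oplus(V_0^*)^b$, where $V_0$ is the natural module, and $b=0$ unless $L$ is linear. Consider the vectors whose components in $V_0$ form a basis of a totally singular subspace, and whose components in $V_0^*$ are independent and vanish on that subspace. As the rank is large, they form one $L$-orbit $O_L$ by Witt's Lemma. This orbit does not depend on the chosen decomposition, and its definition is preserved by semisimilarities and dualities. So $\sum_LO_L$ is a nonzero $E$-orbit which is $A$-invariant, contrary to \eqref{Exc}.
\end{proof}

From now on Case 2 holds, so $Q\to\infty$. The dual $W=W_1\oplus\cdots\oplus W_k$ has the same structure as $V$. For a nonzero $F$-submodule $X$ of $W$ we use the following notation.
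\begin{itemize}
\item $G^X=N_G(X)/C_G(X)$ is the group induced on $X$. It acts faithfully on $\cY^X=\cY/C_G(X)$. Those of its elements which act as multiplications by elements of $F$ form an abelian $p'$-group $Z^X$.
\item The curve $\cC/(X^\perp\rtimes C_G(X))$ is a Galois cover of $\cY^X$ with group $X^*$. We write $V_y\leq X^*$ for its inertia group at $y$. A vector $\chi\in X$ is \emph{ramified at $y$} if $\chi(V_y)\neq0$, and $X$ is \emph{unramified} if all $V_y$ are trivial.
\item A vector $\chi\in X$ is \emph{full} if it has a nonzero component in every $W_i$ with $X\cap W_i\neq0$. It is \emph{good} if it is full and $G_\chi\leq N_G(X)$.
\end{itemize}
Almost all vectors of $X$ are full. If $\chi$ is good, then $\cY_\chi=\cY^X/G^X_\chi$. So by Proposition \ref{Summary},
\begin{equation}\label{Trans}
\text{$G^X_\chi$ is transitive on the points at which a good $\chi$ is ramified.}
\end{equation}
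Since $G^X$ acts semilinearly over $F$, each of its nonidentity elements fixes at most $Q^{-1/2}|X|$ vectors.

\begin{proposition}\label{Toral}
Suppose that almost all vectors of $X$ are good. Then $\delta(G^X)\leq5Q^{-1/2}$ on $\cY^X$. If moreover $|G^X:Z^X|=Q^{o(1)}$, then $Z^X$ is cyclic and one of the following holds.
\begin{enumerate}
\item[(a)] $X$ is unramified, $\cY^X$ is elliptic, $|X|=p$, and $|G^X|\leq6$.
\item[(b)] $\cY^X$ is rational and $|V_y|\geq|X|^{1/2}$ for some $y$.
\end{enumerate}
\end{proposition}
\begin{proof}
For good $\chi$ we have $\gen(\cY_\chi)\leq1$, so $2\gen(\cY^X)-2\leq\sum_{1\neq h\in G^X_\chi}i(h)$. Averaging over the good vectors gives $\delta(G^X)\leq2Q^{-1/2}(\delta(G^X)+2)$, and the first claim follows. Under the second hypothesis $\delta(Z^X)<1/42$. So $\gen(\cY^X)\leq1$ by the Hurwitz bound.

If $X$ is unramified, it embeds in $H^1(\cY^X,\F_p)$. Then $\cY^X$ is elliptic and $|X|=p$. The cyclic group $G^X$ is faithful on this cohomology group, so it contains no nontrivial translation. This gives (a).

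Otherwise let $\Sigma\neq\emptyset$ be the set of points with $V_y\neq0$. At least half of the vectors are ramified at any given point of $\Sigma$, and at least a quarter at any two given points.

If $|Z^X|\leq Q^{1/4}$, almost all vectors have trivial stabilizer in $G^X$. So $|\Sigma|=1$ by \eqref{Trans}. Also $\cY^X=\cY_\chi$ for some ramified $\chi$, so this curve is rational. The group $Z^X$ fixes a point, hence is cyclic.

Suppose $|Z^X|>Q^{1/4}$. The stabilizer of a full vector meets $Z^X$ trivially, so \eqref{Trans} and double counting give $|\Sigma|\leq3|G^X:Z^X|=Q^{o(1)}$. The points of $\Sigma$ therefore have stabilizers of order greater than $24$ in $Z^X$, and $\cY^X$ is rational. As a large abelian $p'$-subgroup of $PGL_2(\K)$, the group $Z^X$ is cyclic and acts freely outside two points. So $|\Sigma|\leq2$.

In both cases the groups $V_y$ generate $X^*$, since $\cY^X$ is rational. This gives (b).
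\end{proof}

Let $U$ be a Sylow $p$-subgroup of $E$, and let $UT$ be its normalizer, with $T$ a Cartan subgroup. For $\emptyset\neq J\subseteq\{1,\dots,k\}$ put $M_J=\bigoplus_{i\in J}W_i^U$.

Both hypotheses of Proposition \ref{Toral} hold for $X=F\chi$, since every full vector generates this module and $|\mathrm{Aut}(F)|=Q^{o(1)}$. They also hold for $X=M_J$. Indeed, a Sylow $p$-subgroup fixes exactly one line in an absolutely irreducible $E$-module. So $N_E(M_J)$ acts on $M_J$ through $F^*$, and
\begin{equation}\label{TI}
\text{if $g\in G$ and $\chi,g\chi$ are full vectors of $M_J$, then $g\in N_G(M_J)$.}
\end{equation}
In particular $E\neq1$. Otherwise we could take $X=W$ and obtain $\gen(\cY)\leq1$.

We use roots and root subgroups of the split $BN$-pair of $E$. For a simple root $\alpha$, let $L_\alpha=\langle U_\alpha,U_{-\alpha}\rangle$, and let $R_\alpha$ be the unipotent radical of the corresponding minimal parabolic subgroup. By Smith's theorem \cite{Smith}, the fixed space of $R_\alpha$ in an absolutely irreducible $E$-module is absolutely irreducible for $L_\alpha$. Since $E\neq1$, we can fix $\alpha$ such that
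$$J=\{i: L_\alpha\text{ acts nontrivially on }W_i^{R_\alpha}\}$$
is not empty. For the rest of the argument put
$$X=\bigoplus_{i\in J}W_i^{R_\alpha},\qquad H=G^X,\qquad M^+=M_J=X^{U_\alpha},\qquad M^-=X^{U_{-\alpha}} .$$
The image $\bL$ of $L_\alpha$ in $H$ is a central quotient of $SL_2(s)$, $SU_3(s)$, ${}^2B_2(s)$, or ${}^2G_2(s)$, where $s$ is at least a fixed positive power of $Q$. Distinct Sylow $p$-subgroups $S,S'$ of $\bL$ meet trivially, each of them permutes the others regularly, and
\begin{equation}\label{Split}
X=X^{S'}\oplus[X,S],\qquad X^S\subseteq[X,S].
\end{equation}
We call a vector of $X$ \emph{extremal} if it is fixed by a Sylow $p$-subgroup of $\bL$.

\begin{proposition}\label{Edge}
We have $\bL\trianglelefteq H$ and $|H:\bL Z^X|=Q^{o(1)}$. Every full vector of $X$ which is not extremal is good.
\end{proposition}
\begin{proof}
The group $N_E(X)$ is parabolic. If it contains $L_\beta$ for a simple root $\beta\neq\alpha$, then $L_\beta$ is trivial on $X$, being generated by conjugates of $U_\beta\leq R_\alpha$. So the image of $N_E(X)$ is generated by $\bL$ and the image of $T$. Hence $\bL$ is characteristic in this image and normal in $H$. A subgroup of index at most $3$ in $T$ induces inner automorphisms of $\bL$, and it maps into $\bL Z^X$ by Schur's Lemma. This gives the bound on the index.

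Let $\chi$ be full and not extremal, and let $g\in G_\chi$. Then $g$ preserves $J$, and $gX=\bigoplus_{i\in J}W_i^{R'}$ with $R'=gR_\alpha g^{-1}$. By the Bruhat decomposition, after moving $\chi$ by an element of $UT$ we may assume $R'=wR_\beta w^{-1}$, with $\beta$ simple and $w$ in the Weyl group. If $w\beta\neq\pm\alpha$, then $R'$ contains $U_\alpha$ or $U_{-\alpha}$, and $\chi$ would be extremal. So $wL_\beta w^{-1}=L_\alpha$.

For $i\in J$, the fixed spaces of $R_\alpha$ and $R'$ in an irreducible summand of $W_i$ are therefore irreducible $L_\alpha$-modules. They meet nontrivially because $\chi$ is full, so they coincide. Thus $gX=X$.
\end{proof}

Our aim is to show that the following condition is impossible:
\begin{equation}\label{Hyp}
\text{no $H$-orbit contains more than half of the vectors of $M^+$.}
\end{equation}
Under \eqref{Hyp} we can fix full vectors $\chi^+\in M^+$ and $\chi^-\in M^-$ in different $H$-orbits. Also, as an $\F_p\bL$-module, $X$ is then neither the module $\F_s^2$ for $SL_2(s)$ nor the module $\F_s^7$ for ${}^2G_2(s)$. For these two modules $T$ is transitive on $M^+\setminus\{0\}$.

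\begin{proposition}\label{Vector}
Assume \eqref{Hyp}. Then almost all vectors of $X$ are good, and there is a good $\chi$ such that $\bL_\chi$ is a $p'$-group.
\end{proposition}
\begin{proof}
There are fewer than $(|S|+1)|M^+|$ extremal vectors. For the four types of $\bL$ we have $|S|=s,s^3,s^2,s^3$ respectively. Since $\F_s^2$ is excluded, Steinberg's tensor product theorem gives $|X/M^+|\geq s^{3/2},s^4,s^3,s^6$ respectively; see \cite[Section 5.4]{KL}. The first claim follows from Proposition \ref{Edge}. For the second it suffices to find a full vector fixed by no element of order $p$ of $\bL$.

{\bf Suppose $\bL\neq{}^2G_2(s)$.} Let $\chi=\chi^+-\chi^-$. Suppose that $\chi$ is fixed by an element $u$ of order $p$, lying in the Sylow subgroup $S$. If $S$ fixes one of $\chi^\pm$, then $u$ fixes the other. That vector is then fixed by two Sylow subgroups, contrary to \eqref{Split}. So there is $v\in S$ with $vM^-=M^+$. Modulo $[X,S]$, the vector $\chi$ equals the nonzero vector $\chi^+-v\chi^-$ of $M^+$. Hence $\chi\notin[X,S]$.

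The component $\chi_0$ of $\chi$ in some irreducible $\F_Q\bL$-summand $X_0$ thus lies outside the hyperplane $[X_0,S]$. So $\chi_0$ generates $X_0$ under $S$. It follows that $u$ is not central in $S$, which leaves only $SU_3(s)$. In that case $v\mapsto(v-1)\chi_0$ defines a nonzero homomorphism $S\to[X_0,S]/[X_0,S,S]$, whose kernel is invariant under the normalizer of $S$. This normalizer is irreducible on $S/[S,S]$. So the kernel is $[S,S]$, the center of $S$. As the kernel contains $u$, we have a contradiction.

{\bf Suppose $\bL={}^2G_2(s)$.} Decompose each $W_i^{R_\alpha}$, $i\in J$, into irreducible $\F_p\bL$-modules. If there are at least two summands in all, take $\chi$ with a nonzero component from $M^+$ in one of them and nonzero components from $M^-$ in the others. Then $\bL_\chi$ normalizes two Sylow subgroups, so it is a $p'$-group.

If $X$ is irreducible, then $|X|\geq s^{27}$, since the nontrivial tensor factors have dimension $7$ or $27$ and $\F_s^7$ is excluded. The group $\bL$ has fewer than $s^5$ elements of order $3$, and it is generated by five conjugates of any of them \cite[Theorem 5.1]{GS}. Together these elements fix fewer than $s^5|X|^{4/5}<|X|$ vectors.
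\end{proof}

\begin{proposition}\label{Ramified}
Assume \eqref{Hyp}. Then there is $y\in\cY^X$ with $|V_y|\to\infty$.
\end{proposition}
\begin{proof}
Let $\chi$ be as in Proposition \ref{Vector}. The cover $\cY^X\to\cY^{F\chi}$ is Galois with group contained in $H_\chi$, so the $p$-part of its degree is $Q^{o(1)}$. If $|F\chi|>p$, Proposition \ref{Toral} gives an inertia group of order at least $Q^{1/2}$ for $F\chi$. Hence some $V_y$ for $X$ has order at least $Q^{1/2-o(1)}$.

We may therefore assume that $Q=p\to\infty$ and $|J|=1$, and it suffices to show that $X$ is ramified. Suppose it is not. Now $|G:E|$ and $|H:\bL|$ are prime to $p$.

Let $\chi\in X$ be any vector such that $\bL_\chi$ is a $p'$-group. Then $\chi$ is good and $\cY^X\to\cY_\chi$ is tame. Each vector of $X$ fixed by $H_\chi$ defines an $\F_p$-cover of $\cY_\chi$. This cover becomes unramified on $\cY^X$, so it is unramified. Since $\gen(\cY_\chi)\leq1$, and by Proposition \ref{Toral}(a) for $\F_p\chi$, we obtain
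\begin{equation}\label{Line}
X^{H_\chi}=\F_p\chi,\quad\text{and $N_H(\F_p\chi)$ induces a group of order at most $6$ on $\F_p\chi$.}
\end{equation}

Write $s=p^a$ and $X=X_0\otimes M_0$, with $X_0$ absolutely irreducible for $\bL$ and $\bL$ trivial on $M_0$. The group $\bL$ has type $SL_2$ or $SU_3$. As $X_0$ is defined over $\F_p$, over $\K$ it is the tensor product of the first $a$ Frobenius twists of a single module. This module has highest weight $j$ for $SL_2$ and $(j,j)$ for $SU_3$, with $j\geq1$ bounded. The group $T\cap L_\alpha$ induces on $M^+$ all $j$-th powers in $\F_p^*$. We distinguish three cases.

{\bf Suppose $\dim M_0\geq2$.} By Proposition \ref{Toral}, $G^{M^+}$ embeds in $PGL_2(\K)$. It has a central $p'$-element of order greater than $2$, so it is cyclic. The group $H$ preserves the tensor decomposition, and $H=\bL\,N_H(M^+)$. So $H$ commutes with $1\otimes\gamma$ for some nonscalar endomorphism $\gamma$ of $M_0$. Write $M^\pm=\xi^\pm\otimes M_0$, and choose $m\in M_0$ with $m,\gamma m$ independent. The vector $\chi=\xi^+\otimes m+\xi^-\otimes\gamma m$ has a $p'$-stabilizer in $\bL$, and $H_\chi$ fixes $(1\otimes\gamma)\chi\notin\F_p\chi$. This contradicts \eqref{Line}.

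{\bf Suppose $X=X_0$ and $\dim X\neq3$.} By \eqref{Hyp} we have $j\geq2$. Since $p$ is large, $X\otimes\K$ is dual to the space of forms of multidegree $(j,\dots,j)$ on $(\PP^1)^a$, or on the $a$-th power of the flag variety in $\PP^2\times\PP^2$. The conjugates of $M^+$ correspond to evaluation at points, any two of which differ in every projective factor. The total degree, $aj$ or $2aj$, is at least $3$. Products of linear forms then show that any four conjugates of $M^+$ are independent. So the stabilizer of $\chi^++\chi^-$ preserves $\{\chi^+,\chi^-\}$. It fixes both vectors, since they lie in different orbits. This contradicts \eqref{Line}.

{\bf Suppose $X=X_0$ and $\dim X=3$.} Then $\bL=\Omega_3(p)$ and $H\leq PGL_2(p)\times\F_p^*$. Since $|G^{M^+}|>6$, the cover $\cZ_{\chi^+}\to\cY_{\chi^+}$ is ramified. The map $\cY^X/H_{\chi^+}\to\cY_{\chi^+}$ has degree prime to $p$, because $U$ is a Sylow subgroup of $G$. So the pullback of the cover is ramified at some point. Choose $y\in\cY^X$ above this point.

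As $X$ is unramified, $H_y=S\rtimes C$, where $S$ is the subgroup of order $p$ fixing $\chi^+$. The inertia group above $y$ in $X^*\rtimes H$ is isomorphic to $H_y$. It acts on the affine line $(M^+)^*$, with $S$ acting by nontrivial translations. So $C$ acts on $S$ and on $(M^+)^*$ by the same character $\theta$. Its eigenvalues on $X$ are therefore $\theta^{-1},\theta^{-2},\theta^{-3}$. The middle eigenvector is nonsingular, so \eqref{Line} applies to it. Hence $m=|C|\leq12$.

If $\nu\geq1$ is the lower ramification break at $y$, the image of $y$ contributes $1+\nu/m-(\nu+1)/(pm)$ to $\delta(H)$. We have $\delta(H)>0$, because $X$ embeds in $H^1(\cY^X,\F_p)$, and $\delta(H)=o(1)$ by Proposition \ref{Toral}. So $\cY^X/H$ is rational, $\nu$ is bounded, and the other branch points contribute less than $1$ in total. Thus there is at most one of them, and it is tame. Let $e$ be its ramification index, with $e=1$ if there is none. Then
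$$\delta(H)=\frac\nu m-\frac1e-\frac{\nu+1}{pm}.$$
We may assume that $\nu/m$ is constant. Then $\delta(H)=o(1)$ forces $1/e=\nu/m$ eventually. So $\delta(H)<0$, a contradiction.
\end{proof}

\begin{proposition}\label{Dense}
Some $H$-orbit contains more than half of the vectors of $M^+$.
\end{proposition}
\begin{proof}
Assume \eqref{Hyp}. Take $y$ as in Proposition \ref{Ramified}, and let $I=H_y=P\rtimes C$. For each $g\in H$, almost all $\chi$ are good and ramified at both $y$ and $g^{-1}y$. By \eqref{Trans},
\begin{equation}\label{Same}
g\chi\in I\chi\quad\text{for almost all $\chi\in X$, uniformly in $g\in H$.}
\end{equation}

Suppose $P\cap\bL\neq1$. Then $I$ normalizes the unique Sylow subgroup $S$ of $\bL$ containing $P\cap\bL$. Let $\pi:X\to X/[X,S]$ be the projection, and choose $g\in\bL$ not normalizing $S$. By \eqref{Split}, the map $\chi\mapsto(\pi\chi,\pi g\chi)$ is surjective. By \eqref{Same}, almost all pairs of vectors of $X/[X,S]$ lie in a common $I$-orbit. So one orbit contains almost all of $X/[X,S]$. For $S'\neq S$ we have $N_H(S)=S\,(N_H(S)\cap N_H(S'))$, and $X/[X,S]\cong X^{S'}$ as a module for the second factor. Hence one $H$-orbit contains almost all of $X^{S'}$, contrary to \eqref{Hyp}.

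Suppose $P\cap\bL=1$. By Proposition \ref{Edge}, the cyclic group $C\cap\bL Z^X$ has index $Q^{o(1)}$ in $I$. Elements of $\bL$ have order $O(|S|)$, so the $I$-orbit of any submodule $F\chi$ has size at most $|S|s^{o(1)}$. By \eqref{Same}, for almost all $\chi$ at least half of the elements $g\in\bL$ satisfy $g\chi\in I\chi$. For such $\chi$, the stabilizer of $F\chi$ has index at most $|S|s^{o(1)}$ in $\bL$.

A proper subgroup of such small index lies in a Borel subgroup, by the lists of maximal subgroups in \cite{BHR}. It has index $s^{o(1)}$ there. It then contains the Sylow subgroup, because a subgroup of index $s^{o(1)}$ in a Cartan subgroup is still irreducible on each $p$-chief factor of the Borel subgroup. A $p$-group acting $F$-linearly on $F\chi$ fixes $\chi$. So almost all $\chi$ are extremal, contrary to the count in the proof of Proposition \ref{Vector}.
\end{proof}

\begin{proposition}\label{NoCase2}
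Case 2 in Proposition \ref{Structure} does not occur.
\end{proposition}
\begin{proof}
The group $Z^{M^+}$ is cyclic by Proposition \ref{Toral}, so it has order less than $Q$. By Proposition \ref{Dense} and \eqref{TI}, we get $|M^+|\leq2|G^{M^+}|\leq Q^{1+o(1)}$. Hence $J$ consists of a single index $i$.

The group $T\cap L_\alpha$ is trivial on $W_{i'}^U$ for $i'\neq i$. It is nontrivial on $W_i^U$, since otherwise $X$ would involve the Steinberg module of $\bL$, whose dimension is unbounded. By the Frattini argument $A=E\,N_A(U)$, so $N_A(U)$ is transitive on the $W_i$. If $k\geq2$, two conjugates of $T\cap L_\alpha$ therefore generate a noncyclic subgroup of $Z^{W^U}$. This contradicts Proposition \ref{Toral}.

So $k=1$ and $M^+=W^U$. The $G$-orbit containing more than half of $W^U$ is invariant under $N_A(U)$, hence under $A$. This contradicts \eqref{Exc}.
\end{proof}

We can now prove the results stated in the Introduction.

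\begin{proof}[Proof of Theorem \ref{Main}]
An inseparable indecomposable function is equivalent to $x^p$, so let $f$ be separable. By Propositions \ref{Structure}, \ref{NoCase1}, and \ref{NoCase2}, we have $\gen(\cY)\leq1$ once $n$ exceeds an absolute constant.

Suppose that $\cC\to\cY$ is unramified. Then $W$ embeds in $H^1(\cY,\F_p)$, so $r=1$ and both curves are elliptic. The group $G\leq\F_p^*$ is cyclic and $\cC/G$ is rational, so $G$ is nontrivial and fixes a point of $\cC$. Taking this point as the origin gives Case 2.

Suppose that $\cC\to\cY$ is ramified. Then Case 1 holds by Proposition \ref{Summary}. It remains to check that $\cY$ is rational for large $n$, as claimed in the Introduction. Suppose that $\cY$ is elliptic, and let $V_y=V$. Every $\chi\neq0$ is ramified at all points of $Gy$, so $|G:G_\chi|\leq|G_y|\leq24$. Thus $G$ has bounded exponent. Since it acts on an elliptic curve, it has bounded order. Every $\cY_\chi$ is rational, so every $G_\chi$ is nontrivial. Hence some $h\neq1$ has a fixed space of bounded index in $W$. The fixed spaces of the boundedly many $A$-conjugates of $h$ meet in $0$, so $n$ is bounded.
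\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
By Theorems \ref{ThGTZ} and \ref{Main}, the function over $\F_q$ associated with $g_B$ is equivalent to a polynomial. So some $\gamma\in\mu_{q+1}$ has a single preimage $\beta\in\mu_{q+1}$ under $g_B$. The numerator of $g_B-\gamma$ is then a scalar multiple of $(x-\beta)^n=x^n-\beta^n$.
\end{proof}

\begin{remark}\label{Rem121}
One must have $N\geq121$. The following example is the counterpart in characteristic $11$ of a sporadic function in \cite{GMS}. The curve $\cY:y^2=x^5-x$ has automorphism group $G=GL_2(3)$, defined over $\F_{121}$. Its Hasse--Witt matrix is antidiagonal with entries $5$ and $-5$. So $W=H^1(\cY,\F_{11})$ has dimension $2$, and the Frobenius of $\F_{121}$ acts on $W$ as a scalar of order $10$.

Let $\cC\to\cY$ be the corresponding unramified cover. By the Schur--Zassenhaus Theorem its group over $\cY/G$ is $V\rtimes G$, and $\cC/G\to\cY/G$ descends to $\F_{121}$. The twelve noncentral involutions of $G$ have elliptic quotients, and they generate the pointwise stabilizers of the twelve lines of $W$. By \eqref{Crit} and \eqref{Exc}, we obtain an indecomposable exceptional rational function of degree $11^2$. It is tamely ramified, so it is not equivalent to a polynomial.
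\end{remark}

\section{Appendix}

Here we prove Proposition \ref{Structure}. The argument follows the treatment of affine groups of bounded orbital diameter by Liebeck, Macpherson, and Tent \cite{LMT}. We give it because our hypothesis concerns only the sizes of the orbits.

\subsection{Reduction to the components}

Let $V=V_1\oplus\cdots\oplus V_k$ be a system of imprimitivity with $k$ maximal. The orbit of a vector of $V_1$ has size at most $kn^{1/k}$, so $k\leq40$. The group $A_1$ induced on $V_1$ is irreducible and primitive, and its nonzero orbits have size at least $n^{1/40}/40$.

Let $\F_Q$ be a maximal subfield of $\mathrm{End}(V_1)$ normalized by $A_1$, and let $D=\dim_{\F_Q}V_1$. Let $A_1^0$ be the $\F_Q$-linear part of $A_1$, and put $Z=A_1\cap\F_Q^*$. By primitivity and the choice of $\F_Q$, every normal subgroup of $A_1$ contained in $A_1^0$ spans a full matrix algebra over $\F_Q$.

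In particular, such a subgroup lies in $Z$ if it is abelian. By P.~Hall's theorem, the Fitting subgroup of $A_1^0$ is the central product of $Z$ and extraspecial groups, and it has order at most $D^2|Z|$. If $L_1,\dots,L_t$ are the components of $A_1^0$, then $t\leq\log_2D$ and
$$V_1=Y_0\otimes Y_1\otimes\cdots\otimes Y_t,$$
where $L_j$ acts absolutely irreducibly on $Y_j$ and trivially on the other factors. The centralizer in $A_1^0$ of the generalized Fitting subgroup is $Z$. Also $|\mathrm{Out}(L_j)|=O(\log|L_j|)$, and $|L_j|\leq Q^{D^2}$. Therefore
\begin{equation}\label{Index}
|A_1:ZL_1\cdots L_t|\leq(\log_2Q)\,2^{O(\log^2D)}\,t!\,\prod_j|\mathrm{Out}(L_j)|=n^{o(1)} .
\end{equation}

\subsection{$D$ bounded}

Along a subsequence, each $L_j$ has order either $Q^{o(1)}$ or at least $Q^c$ for a fixed $c>0$. Let $E_1$ be the product of the components of the second kind. They have Lie type in characteristic $p$, by the bounds on degrees of representations in \cite[Section 5.3]{KL}. Transport $\F_Q$ and $E_1$ to each $V_i$, obtaining the algebra $F$ and groups $E_i$.

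By \eqref{Index}, the normal subgroup $A^*=A\cap F^*\prod_iE_i$ has index $Q^{o(1)}$ in $A$. So its image on $V_i$ contains $E_i$. Modulo the central subgroup $A\cap F^*$, it is a subdirect product of nonabelian simple groups, hence a direct product of such groups. Case 2 holds with $E=[A^*,A^*]$.

\subsection{$D$ unbounded}

Assume $D\to\infty$. We claim that $Y_j$ contains a line whose $L_j$-orbit has size $Q^{O(D^{3/4})}$, unless $L_j$ is classical in characteristic $p$ and $Y_j$ is, up to automorphisms and extension of scalars, its natural module, of dimension greater than $\sqrt D$.
\begin{itemize}
\item If $L_j$ is sporadic or has Lie type in a characteristic other than $p$, then $|L_j|=2^{O(\log^2D)}$ by the Landazuri--Seitz bounds \cite[Section 5.3]{KL}.
\item Suppose that $L_j$ is alternating of degree $m$, modulo its center. By \cite{James} and \cite[Section 5.3]{KL}, either $m=O(\sqrt D)$, and the order of $L_j$ is small enough, or $Y_j$ is the fully deleted permutation module, which has an orbit of size at most $m^2$.
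\item Suppose that $L_j$ has Lie type over $\F_s$ in characteristic $p$, with untwisted rank $l$. Then $Y_j$ is a twisted tensor product of $u\leq\log_2D$ nontrivial restricted modules, and $s=Q^{O(u)}$; see \cite[Section 5.4]{KL}. By \cite[Theorem 5.1]{Lub}, for $l>11$ a nontrivial restricted module of dimension at most $l^3/8$ is natural, or is the main composition factor of an exterior square, symmetric square, or adjoint module, up to duality. In the latter cases its dimension has order $l^2$, and the stabilizer of the highest weight line has codimension $O(l)$ in the algebraic group. For every restricted module this codimension is $O(l^2)$. So it is $O(D^{2/3})$ for each factor, except for a natural factor of dimension greater than $\sqrt D$. Such a factor occurs only when $u=1$. Otherwise the highest weight line of $Y_j$ has an orbit of size $Q^{O(D^{2/3}\log^2D)}$.
\end{itemize}
This proves the claim.

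At most one $Y_j$ has dimension greater than $\sqrt D$. Apply \eqref{Index} and the claim to the orbit of a pure tensor. It follows that there is a classical component $L\trianglelefteq A_1$ of rank tending to infinity, and that $V_1$ is a multiple of its natural module. Moreover this module has at least $n^{1/40-o(1)}$ elements, so its multiplicity is at most $40$. Thus the centralizer of $L$ is a linear group of bounded degree in characteristic $p$. Since $\mathrm{Out}(L)$ is solvable, $A_1/L$ has no composition factor isomorphic to $L/Z(L)$.

Let $A^*$ be the kernel of the action of $A$ on the set of the $V_i$. Let $E$ be the smallest normal subgroup of $A^*$ such that $A^*/E$ has no composition factor $L/Z(L)$. Then $E$ is perfect and normal in $A$, and its image on each $V_i$ is the corresponding copy of $L$. So $E$ is a central product of quasisimple groups, and exactly one of them acts nontrivially on each $V_i$. This is Case 1, and Proposition \ref{Structure} is proved.

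\end{document}
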